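\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setenumerate[0]{label=\alph*),leftmargin=*}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\KK}{\mathbb K}
\newcommand{\eps}{\varepsilon}
\newcommand{\kg}{\mathfrak g}
\newcommand{\ka}{\mathfrak a}
\newcommand{\kn}{\mathfrak n}
\newcommand{\kv}{\mathfrak v}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
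\newcommand{\bG}{\mathbf G}
\newcommand{\bS}{\mathbf S}
\newcommand{\bU}{\mathbf U}
\newcommand{\bW}{\mathbf W}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{d}
\newcommand{\bfpar}[1]{\par\medskip\noindent{\bfseries #1}}

\title[Random walks on semisimple homogeneous spaces]{Effective equidistribution of random walks on semisimple homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a semisimple Lie group without compact factors, $\Lambda$ a lattice in $G$, and $\mu$ a Zariski-dense probability measure on $G$ with a finite exponential moment. We prove that a typical $n$-step random translate of a probability measure on $G/\Lambda$ is exponentially close to the Haar measure, up to terms recording the mass that the measure gives to the cusps and to exponentially small balls in the irreducible quotients. When $\Lambda$ is arithmetic, in particular for every irreducible lattice in a non-simple group, we deduce an exponential rate for the walk issued from a point, delayed only by the cusps and by the finite orbits in the irreducible quotients. No arithmetic condition is placed on $\mu$. This extends theorems proved by B\'enard and He for simple groups.

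We replace the dimensional bootstrap by the study of a limit profile, a Lipschitz function of time and of one scale per simple factor. A local rigidity theorem, resting on the sum-product theorem in semisimple algebras, forces this profile to be linear.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}

In the whole paper, $G$ is a connected semisimple real Lie group with finite center and no compact factor, and $\Lambda\subseteq G$ is a lattice. The space $X=G/\Lambda$ carries its Haar probability measure $m_X$, the base point $x_0=\Lambda$, and the quotient of a right-invariant Riemannian metric on $G$. The adjoint group splits as a product $\prod_jG_j$ in such a way that the image $\Lambda_j$ of $\Lambda$ in $G_j$ is an irreducible lattice. We call $X_j=G_j/\Lambda_j$ the \emph{irreducible quotients} of $X$ and write $p_j:X\to X_j$ for the projections. If $\Lambda$ is irreducible, there is only one of them and it is a finite covering.

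We fix a Borel probability measure $\mu$ on $G$, and write $\mu^n$ for its convolution powers and $\Gamma_\mu$ for the group generated by its support. Two assumptions are always in force. The measure is \emph{Zariski-dense}, that is, $\Ad(\Gamma_\mu)$ is Zariski-dense in $\Ad(G)$. It has a \emph{finite exponential moment}, that is, $\|\Ad g\|^\eps$ is $\mu$-integrable for some $\eps>0$.

Measures on $X$ are compared through $\cW_\beta(\nu,\nu')=\sup_f|\nu(f)-\nu'(f)|$, where $\beta\in(0,1]$ is fixed and $f$ runs over the functions such that
\[
\|f\|_\infty+\sup_{x\ne y}\frac{|f(x)-f(y)|}{\dist(x,y)^\beta}\le1 .
\]

\bfpar{Effective equidistribution of random translates.}
Define the concentration function of a probability measure $\nu$ on $X$ by
\[
\cQ(\nu,\delta)=\max_j\,\sup_{y\in X_j}\nu\bigl(p_j^{-1}B_\delta(y)\bigr),
\]
and let $\inj$ be the injectivity radius on $X$. Our first theorem holds for every lattice.

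\begin{thm}[Random translates]\label{thmI}
There exist $C,c>0$, depending only on $X,\mu,\beta$, such that for every probability measure $\nu$ on $X$ and every $n\ge1$,
\[
\int_G\cW_\beta(g\nu,m_X)\dd\mu^n(g)\le Ce^{-cn}+C\,\cQ(\nu,e^{-cn})^c+2\,\nu\{\inj\le e^{-cn}\}.
\]
In particular, $\cW_\beta(\mu^n*\nu,m_X)$ satisfies the same bound.
\end{thm}

B\'enard and He \cite[Theorem 1.2]{BH25} bound $\cW_\beta(\mu^n*\nu,m_X)$ when $G$ is \emph{simple} and $\nu$ has positive dimension on a range of scales. Theorem \ref{thmI} contains their statement and extends it to all semisimple groups without compact factors. In addition, it applies to an individual translate $g\nu$, and it involves $\nu$ at a single scale.

\begin{remark}
The term $\cQ$ is needed. Mass lying over a ball of radius $e^{-Cn}$ in some $X_j$ still lies over an exponentially small ball after $n$ typical steps.
\end{remark}

\bfpar{Effective equidistribution from a point.}
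A walk cannot equidistribute if one of its projections stays in a finite set. We therefore put
\[
W_R=\{x\in X\,:\,|\Gamma_\mu\, p_j(x)|\le R\text{ for some }j\}.
\]
We call $\Lambda$ arithmetic if every $\Lambda_j$ is. By Margulis' theorem \cite{Mar}, this is automatic unless some $G_j$ is a simple group of real rank one.

\begin{thm}[Walks issued from a point]\label{thmII}
Assume that $\Lambda$ is arithmetic. There exists $A=A(X,\mu,\beta)$ such that for all $x\in X$ and $R\ge2$, the bound
\[
\cW_\beta(\mu^n*\delta_x,m_X)\le R^{-1}
\]
holds for every $n\ge A\log R+A\max\{|\log\dist(x,W_{R^A})|,\,\dist(x,x_0)\}$. The first entry of the maximum is omitted if $W_{R^A}$ is empty.
\end{thm}

This conclusion is obtained in \cite[Theorem 1.3]{BH25} for $G$ simple and $\mu$ finitely supported with algebraic entries. For an irreducible lattice in a non-simple group, such as $\SL_2(\mathbb Z[\sqrt2])$ in $\SL_2(\R)\times\SL_2(\R)$, Theorem \ref{thmII} requires nothing beyond our two standing assumptions on $\mu$. If moreover $X$ is compact and $\Gamma_\mu$ has no finite orbit, it gives an exponential rate that is uniform in $x$.

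\medskip
Let us place these statements among earlier works. Equidistribution in Ces\`aro average, without rate, is due to Benoist and Quint \cite{BQ3}, and B\'enard \cite{Ben} removed the average for a class of walks that includes the aperiodic symmetric ones. Rates first appeared on tori, in the work of Bourgain, Furman, Lindenstrauss and Mozes \cite{BFLM}, which He and de Saxc\'e \cite{HS} extended to semisimple acting groups. On quotients of simple groups, rates come from \cite{BH24} for $\SO(2,1)$ and $\SO(3,1)$, and from \cite{BH25} in general. See also Kim and Kogler \cite{KK} for effective density, and \cite{DD,BZ} for random diffeomorphisms. For unipotent flows, Lindenstrauss, Mohammadi and Wang \cite{LMW} treat quotients of $\SL_2(\R)\times\SL_2(\R)$, and Lindenstrauss, Mohammadi and Yang \cite{LMY} have announced the case of any number of $\SL_2$ factors.

\medskip
We add two consequences of Theorem \ref{thmI}, neither of which needs arithmeticity. The first is a polynomial form of the Glasner property. For compact quotients of simple groups, the qualitative property was proved by Fish and Sanadhya \cite{FS}.

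\begin{corollary}[Translates of finite sets]\label{corfinite}
Assume that $\Lambda$ is irreducible. There exist $C,c>0$ such that for every non-empty finite set $Y\subseteq X$, with uniform probability measure $m_Y$, some $\gamma\in\Gamma_\mu$ satisfies $\cW_\beta(\gamma m_Y,m_X)\le C|Y|^{-c}$. In particular, finite $\Gamma_\mu$-orbits equidistribute at a polynomial rate.
\end{corollary}

\begin{corollary}[Few exceptional starting points]\label{corexc}
There exists $A>1$ such that for $R\ge2$ and $n\ge A\log R$, the points $x$ with $\dist(x,x_0)\le n/A$ and $\cW_\beta(\mu^n*\delta_x,m_X)>R^{-1}$ are covered by $R^A$ sets of the form $p_j^{-1}B_{e^{-n/A}}(y)$.
\end{corollary}

\begin{remark}
Our results have three limitations. The constants come from compactness arguments and are not computed. When some $\Lambda_j$ is not arithmetic, we do not show that the centers in Corollary \ref{corexc} can be taken in finite orbits. Finally, we do not treat walks whose Zariski closure is a proper subgroup of $G$, which a full effective version of \cite{BQ3} would include.
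\end{remark}

\subsection{About the proofs}

As in \cite{BG,BFLM,LMW,BH24,BH25}, one has to produce some positive dimension, raise it to almost full dimension, and conclude by a spectral gap. For semisimple groups, the first step (under algebraicity assumptions) and the last one are available from \cite{BH24}. The middle step was missing.

\bfpar{The difficulty.}
The proof in \cite{BH25} uses the irreducibility of the adjoint representation throughout. If $\kg=\kg_1\oplus\kg_2$, a dimensional increment can fail: a measure that looks like Lebesgue measure along $\kg_1$ gains nothing locally. A measure may also follow $\kg_1$ at some scales and $\kg_2$ at others. It may even lie on the graph of a map $\kg_1\to\kg_2$. It then has a full projection and trivial fibers, so treating the factors one after the other detects no gain.

\bfpar{A limit profile.}
We record the mass of $g\nu$ on products of balls, with one radius for each simple factor. Along a sequence of counterexamples, the rescaled logarithms of these masses converge to a Lipschitz function $u(t,s)$ of time and scales. It is non-decreasing in $t$, hence has a limit $v(s)$ as $t\to-\infty$. We show that the $i$-th coordinate of every subgradient of $v$ is $0$ or $\dim\kg_i$. This makes $v$ concave in each variable. A Liouville inequality in $\Lambda$ shows that $v$ is unbounded in each variable, so the slope $0$ never occurs, and the dimension is full. Limits of branching functions of several variables are used in incidence geometry by Cohen, Pohoata and Zakharov \cite{CPZ}. Subgradients and inf-convolution are borrowed from the theory of viscosity solutions \cite{CIL}.

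\bfpar{Local rigidity.}
The statement about subgradients is Theorem \ref{thmlocal}. If there is no gain, equality propagates to all sums and intersections of the random subspaces. Here we build on the submodularity of covering numbers from \cite{BH24}, and on the treatment of invariant lattices of subspaces in \cite[Section 5]{BH25}. From these equalities we extract an approximate group that is almost preserved by many projectors, and apply the sum-product theorem of \cite{HS}. This follows the pattern of Bourgain's projection theorem \cite{Bou,He}. An inverse theorem of a similar nature, for isotypic representations of $\SL_2$ and Lebesgue-distributed directions, is stated in \cite{LMY}. We do not use the projection or multislicing theorems of \cite{BH25}.

\bfpar{Finite orbits.}
If the walk hits a tiny ball too often, conditioning on this event yields an almost invariant measure with small support. Running the walk on pairs of points shows that most points of the support are nearly commensurable. This plays the role of taking differences for affine walks on tori \cite{HLL}. The acting group is then close to a rational one, and the product formula makes it integral.

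\subsection{Conventions and notations}

We write $\kg=\kg_1\oplus\dots\oplus\kg_r$ for the decomposition of the Lie algebra of $G$ into simple ideals, $d_i=\dim\kg_i$ and $d=\dim\kg$. For $w\in\kg$, we abbreviate $\Ad(g)w$ to $gw$ and denote by $w^{(i)}$ the component in $\kg_i$. The results do not depend on the right-invariant metric, so we use the scalar product attached to a Cartan involution. We put $\|g\|=\|\Ad g\|=\|\Ad g^{-1}\|$. Then $g$ acts on $X$ as a $\|g\|$-bi-Lipschitz map. The image of $\mu$ under inversion is $\check\mu$. The ball of radius $\rho$ about $0$ in a vector space $V$ is $B^V_\rho$.

The height of $x\in X$ is $\hgt(x)=\min\{\|a\|:x=a\Lambda\}$. One has $\inj(x)\gg\hgt(x)^{-1}$, and by reduction theory the three quantities $1+\log\hgt(x)$, $1+\dist(x,x_0)$ and $1+|\log\inj(x)|$ are comparable. Implicit constants, and the letters $c,C$, may depend on $X,\mu,\beta$.

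\bfpar{Sequences.}
Most arguments concern a sequence of data, whose index we omit, along which a parameter $n$ tends to infinity. We write $a\lessapprox b$ for $a\le e^{o(n)}b$, and $a\approx b$ if also $b\lessapprox a$. An event is \emph{large} if its probability is $\gtrapprox1$. It is \emph{negligible} if its probability is eventually at most $e^{-cn}$ for some $c>0$. An event that is not negligible is large along a subsequence. Given a large event and countably many negligible ones, a diagonal argument allows us to remove a proportion $o(1)$ of the former so that it eventually avoids each of the latter. When the parameter is called $T$, these words refer to $T$.

\section{Reduction of the main results and overview}

We collect the standard estimates we need, state two key propositions, and derive the results of the introduction from them.

\subsection{Standard estimates}

Let $G=K\exp(\ka^+)K$ be the Cartan decomposition and $\cF=G/P$ the full flag variety. For $g=k\exp(\kappa(g))k'$, put $\xi_g=kP$. A function on $\cF^J$ is \emph{regular} if it is $K^J$-finite. Regular functions are real-analytic, so they form a domain. Their quotients are called \emph{rational}.

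\begin{lemma}\label{std}
The following hold, for some $c>0$ that may depend on $\mathcal V$ in b) and on $V$ in c).
\begin{enumerate}
\item There is a vector $\kappa_\mu$ in the interior of $\ka^+$ such that for each $\eps>0$, the measure $\mu^n\{\|\kappa(g)-n\kappa_\mu\|>\eps n\}$ decays exponentially.
\item Let $\mathcal V$ be a finite-dimensional normed space of regular functions on $\cF^J$. Let $g_1,\dots,g_J$ be independent, with $g_l\sim\mu^{n_l}$ and $n_l\ge n$. For $\varphi\in\mathcal V$ of norm $1$ and $\rho\ge e^{-n}$, we have $\PP\bigl(|\varphi(\xi_{g_1},\dots,\xi_{g_J})|\le\rho\bigr)\ll\rho^c$.
\item Let $V$ be a finite-dimensional real representation of $G$ without non-zero fixed vector. For $w,w'\in V$ with $w\ne0$, we have $\mu^n\{\|gw-w'\|\le e^{cn}\|w\|\}\ll e^{-cn}$.
\item For $x\in X$, we have $\int\hgt(gx)^c\dd\mu^n(g)\ll1+e^{-cn}\hgt(x)$.
\item For $x\ne y$, we have $\int\dist(gx,gy)^{-c}\dd\mu^n(g)\ll1+e^{-cn}\bigl(\hgt(x)+\dist(x,y)^{-1}\bigr)$.
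\item There is $l\ge1$ such that for $\chi\in C_c^\infty(X)$, $f=\chi-m_X(\chi)$ and $g\in G$,
\[
|\langle f\circ g,f\rangle|\ll\bigl(\min\nolimits_i\|\Ad(g)_{|\kg_i}\|\bigr)^{-c}\,\|\chi\|_{C^l}^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Item a) is \cite[Theorems 10.9, 13.17]{BQ}. Item d) is the recurrence theorem of Eskin and Margulis \cite{EM}, see also \cite[Section 3]{BH24}. Item f) is the usual decay of matrix coefficients \cite{KM,KS}.

The members of a finite-dimensional space of regular functions on $\cF$ can be written $kP\mapsto\ell(kv)$, where $v$ is the highest weight vector of one proximal irreducible representation and $\ell$ is a linear form. So for $J=1$, item b) is the H\"older regularity of the stationary measure together with the exponential convergence of $\xi_g$ to it \cite[Chapter 14]{BQ}. The general case follows by induction on $J$ and Fubini's theorem.

For c), we may assume $V$ irreducible. Its highest restricted weight space $V^+$ is proper. By b) for $\check\mu$ and $\mu$, outside an exponentially small set, the component of $k'w$ in $V^+$ has norm at least $e^{-\eps n}\|w\|$, and $\dist(w',kV^+)\ge e^{-\eps n}\|w'\|$. By a), $\|gw\|/\|w\|$ is then exponentially large and $gw$ makes an exponentially small angle with $kV^+$. Taking $\eps$ small gives c).

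For e), note that either $\dist(gx,gy)\gg\hgt(x)^{-1}\|g\|^{-3}$, or $\dist(gx,gy)\gg\|gw\|$, where $w$ is a shortest vector with $y=\exp(w)x$. By c) and the moment assumption, for $s$ small and $n_0$ large,
\[
\int\dist(gx,gy)^{-s}\dd\mu^{n_0}(g)\le\tfrac12\dist(x,y)^{-s}+C\hgt(x)^s .
\]
It remains to iterate this inequality and use d).
\end{proof}

By d), $m_X\{\hgt>t\}\ll t^{-c}$. Hence for $\rho\in(0,1/2]$ there are $\rho^{-O(1)}$ smooth functions $\chi_a\ge0$, each supported in a ball of radius $\rho$, such that $\|\chi_a\|_{C^l}\le\rho^{-O(1)}$, $\sum\chi_a\le1$ and $m_X(\sum\chi_a)\ge1-\rho$. With $f_a=\chi_a-m_X(\chi_a)$, every measure $\nu$ of mass at most $1$ satisfies
\begin{equation}\label{partition}
\cW_\beta(\nu,\nu(X)m_X)\ll\rho^\beta+\sum\nolimits_a|\nu(f_a)| .
\end{equation}

\subsection{Full dimension and closing}

Fix $c_0>0$ such that d) and e) hold with $c=2c_0$ on $X$ and on each $X_j$.

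\begin{proposition}[Full dimension]\label{propfull}
Consider a sequence of data $(n,m,T,\nu)$, where $m\ge3n/4$ and $\nu$ is a probability measure on $\{\hgt\le e^{c_0n}\}$. Assume
\[
T\to\infty,\qquad T=o(n),\qquad T=o\bigl(|\log\cQ(\nu,e^{-c_0n})|\bigr).
\]
Then for every $\eta>0$ and $(g,x)\sim\mu^m\otimes\nu$, the event $g\nu(B_{e^{-T}}(gx))\ge e^{-(d-\eta)T}$ is negligible with respect to $T$.
\end{proposition}

\begin{proposition}[Closing]\label{propclose}
Assume that $G$ is adjoint and that $\Lambda$ is irreducible and arithmetic. Consider a sequence of data $(n,m,N,x,y)$ with
\[
N\to\infty,\quad\log N+\log\hgt(x)=o(m),\quad m=o(n),\quad\mu^m*\delta_x(B_{e^{-n}}(y))\ge N^{-1}.
\]
Then there is $c>0$ such that, along a subsequence, $x$ is within $e^{-cn}$ of a point whose $\Gamma_\mu$-orbit has at most $N^{O(1)}$ elements.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thmI}]
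Restricting and normalizing $\nu$ accounts for the last term of the bound. So we assume that $\nu$ is supported on $\{\hgt\le e^{c_0n}\}$, and show that the integral is at most $Ce^{-cM}$, where $M=\min(n,|\log\cQ(\nu,e^{-c_0n})|)$. If this is false, then for each integer $J$ there is an example whose integral exceeds $Je^{-M/J}$. The integral is at most $2$, so $T=M/\sqrt J$ tends to infinity. Moreover $T=o(M)$ and the integral is at least $e^{-o(T)}$.

Let $k=\lfloor c_1T\rfloor$, with $c_1$ so small that $\mu^k\{\|g\|>e^{T/2}\}$ is exponentially small in $T$. For $\eta>0$ and $h\sim\mu^{n-k}$, let $\nu'$ be the restriction of $h\nu$ to the set of points $x$ with $\hgt(x)\le e^{T/2}$ and $h\nu(B_{e^{-T}}(x))\le e^{-(d-\eta)T}$. By Proposition \ref{propfull} and Lemma \ref{std} d), the expected discarded mass is exponentially small in $T$. Convolving $\nu'$ with the uniform measure on the ball of radius $e^{-T}/2$ in $G$ produces a density $\psi\ll e^{\eta T}$. For $f=\chi-m_X(\chi)$, the Cauchy--Schwarz inequality gives
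\[
\int|\langle\psi,f\circ g\rangle|\dd\mu^k(g)\le\|\psi\|_2\Bigl(\iint|\langle f\circ g,f\circ g'\rangle|\dd\mu^k(g)\dd\mu^k(g')\Bigr)^{1/2}.
\]
Given $g$, apply Lemma \ref{std} c) to a unit vector $w\in\kg_i$ with $\|gw\|\le1$. It shows that $g'g^{-1}$ is exponentially large on every $\kg_i$, outside an exponentially small set of $g'$. By Lemma \ref{std} f), and after accounting for the smoothing error, we find
\[
\int|g\nu'(f)|\dd\mu^k(g)\ll e^{(\eta-c_2)T}\|\chi\|_{C^l},
\]
with $c_2>0$ independent of $\eta$. Take $\eta=c_2/2$ and use \eqref{partition} with $\rho=e^{-\eps T}$ and $\eps$ small. The integral in the theorem is then exponentially small in $T$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmII}]
Suppose there is a sequence of counterexamples $(x,n,R)$ with $A\to\infty$. Put $N=R^{\sqrt A}$. Then $\log N+\log\hgt(x)=o(n)$, so we can choose $m=o(n)$ with $\log N+\log\hgt(x)=o(m)$. Apply Theorem \ref{thmI} to $\nu=\mu^m*\delta_x$ and the time $n-m$. The first and third terms are exponentially small in $n$, the third one by Lemma \ref{std} d). Hence $\cQ(\nu,e^{-cn/2})\ge R^{-O(1)}\ge N^{-1}$. Along a subsequence, Proposition \ref{propclose} applies in one of the $X_j$, with $cn/2$ in place of $n$. As $N^{O(1)}\le R^A$ eventually, we get $|\log\dist(x,W_{R^A})|\gg n$, contradicting the lower bound on $n$.
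\end{proof}

\begin{proof}[Proof of Corollaries \ref{corfinite} and \ref{corexc}]
For the first, apply Theorem \ref{thmI} to $m_Y$ and let $n\to\infty$. For the second, \eqref{partition} provides $R^{O(1)}$ functions $f$ of H\"older norm at most $1$ such that each exceptional point satisfies $\mu^n*\delta_x(f)-m_X(f)\ge R^{-O(1)}$ for one of them. Fix $f$, and among these points choose a maximal set $Y$ whose elements are $2e^{-cn}$-separated in every $X_j$. Theorem \ref{thmI}, applied to $m_Y$, gives $|Y|\le R^{O(1)}$. Maximality gives the covering.
\end{proof}

\subsection{Overview of the paper}

Section \ref{seclocal} proves the local rigidity theorem. Section \ref{secprofile} constructs the limit profile and proves Proposition \ref{propfull}. Section \ref{secclose} proves Proposition \ref{propclose} and does not depend on the two previous sections.

\section{A local rigidity theorem}\label{seclocal}

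This section takes place in $\kg$, and the lattice plays no role. Let $\lambda_i>0$ be the largest eigenvalue of $\ad(\kappa_{\check\mu})$ on $\kg_i$. Fix an integer $L\ge1+\max_i\lambda_i$, and a rational number $\zeta\in(0,1)$ such that, for each $i$, all other eigenvalues on $\kg_i$ are smaller than $\zeta\lambda_i$.

Given $n\ge1$, a probability measure $\theta$ on $\kg$, a point $z\in\kg$ and $s\in\R^r$, put
\[
F_z(B)=-\frac1n\log\theta(z+B),\qquad B(s)=B_n(s)=\sum_iB^{\kg_i}_{e^{-s_in}} .
\]
For $\alpha\in[0,1]^r$, we say that $z$ has \emph{slope $\alpha$ up to $\eps$} if
\[
F_z(B(s))\ge F_z(B(0))+\sum_i\alpha_id_is_i-\eps\qquad\text{for all }s\in[-L,L]^r .
\]

\begin{thm}[Local rigidity]\label{thmlocal}
For every $\eta>0$ there is $\eps>0$ such that the following holds for all large $n$ and all $\theta$. Let $z\sim\theta$ be independent of a pair $(g,g')$ with marginals $\mu^n$ and $\mu^{\lfloor\zeta n\rfloor}$. With probability at least $1-e^{-\eps n}$, whenever $z$ has some slope $\alpha\in[0,1]^r$ up to $\eps$, we have:
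\begin{enumerate}
\item $F_z(g^{-1}B(0))\ge F_z(B(0))-\eta$;
\item if $\alpha_i\in[\eta,1-\eta]$ for some $i$, then
\[
\max\{F_z(g^{-1}B(0)),\,F_z(g'^{-1}B(0))\}\ge F_z(B(0))+\eps .
\]
\end{enumerate}
\end{thm}

Suppose the theorem fails. There is then a sequence of counterexamples with $\eps\to0$ and $n\to\infty$, in which the event of failure is large. Cutting $[0,1]^r$ into $n^r$ cubes and passing to a subsequence, we may assume that $\alpha$ is fixed. For the rest of the section, $Z_0$ denotes the set of points having slope $\alpha$ up to a given error $o(1)$. It is enough to prove the following two claims.
\begin{itemize}
\item[(A)] For each $\eta>0$, the event that $z\in Z_0$ and a) fails is negligible.
\item[(B)] If the event that $z\in Z_0$ and the maximum in b) is at most $F_z(B(0))+o(1)$ is large, then $\alpha\in\{0,1\}^r$.
\end{itemize}

\subsection{Submodularity and the subcritical bound}

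\begin{lemma}\label{lemconvex}
Let $B,B'\subseteq\kg$ be symmetric convex bodies. If $B'\subseteq B$, then
\begin{equation}\label{doubling}
\int\frac{\theta(z+B)}{\theta(z+B')}\dd\theta(z)\ll\frac{\vol B}{\vol B'} .
\end{equation}
In all cases,
\begin{equation}\label{submod}
\int\frac{\theta(z+B)\,\theta(z+B')}{\theta(z+B\cap B')\,\theta(z+2B+2B')}\dd\theta(z)\ll1 .
\end{equation}
\end{lemma}

\begin{proof}
The integral of $1/\theta(z+B')$ over any translate of $\frac12B'$ is at most $1$. By Fubini's theorem, the left side of \eqref{doubling} is therefore at most the number of translates of $\frac12B'$ needed to cover $B$.

For \eqref{submod}, write the numerator as an integral over $y\in z+B$ and $y'\in z+B'$, and integrate in $z$ first. The point $z$ ranges over $(y+B)\cap(y'+B')$. This set is empty unless $y'\in y+B+B'$, and it is covered by $O(1)$ translates of $\frac12(B\cap B')$. Moreover $z+2B+2B'\supseteq y+B+B'$. So the inner integral is $O(1/\theta(y+B+B'))$, and integrating in $y'$ and $y$ gives the result.
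\end{proof}

By \eqref{doubling} and Markov's inequality, dilating a body by $e^{\eps n}$ changes $F_z$ by $O(\eps)$ outside a negligible event. We use this without further comment.

A subspace $U\subseteq\kg$ is \emph{graded} if it is the sum of the $U^{(i)}=U\cap\kg_i$. A \emph{filtration} is a non-decreasing right-continuous family $\bU=(U_a)_{a\in\R}$ of graded subspaces, equal to $0$ for $a<-L$ and to $\kg$ for $a\ge L$. Sums and intersections of filtrations are taken level by level. Let $B[\bU]$ be the convex hull of the balls $B^{U_a}_{e^{-an}}$, and put
\[
\ell(\bU)=\sum_i\alpha_i\sum_aa\bigl(\dim U_a^{(i)}-\dim U_{a^-}^{(i)}\bigr),\qquad
\Delta_z(\bU)=F_z(B[\bU])-F_z(B(0))-\ell(\bU).
\]
Grassmann's formula gives $\ell(\bU\cap\bU')+\ell(\bU+\bU')=\ell(\bU)+\ell(\bU')$. For $z\in Z_0$, we have $\Delta_z(\bU)\ge-O(1)$ for every filtration, and $\Delta_z(\bU)\ge-o(1)$ when all the $U_a$ are ideals.

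For $\xi=kP\in\cF$, let $\bW(\xi)$ be the filtration whose level $a$ is the image under $k$ of the sum of the eigenspaces of $\ad(\kappa_{\check\mu})$ with eigenvalue at least $-a$. Define $\bW'(\xi)$ in the same way from $\zeta\kappa_{\check\mu}$. Then $\ell(\bW)=\ell(\bW')=0$, because $\ad(\kappa_{\check\mu})$ has trace zero on each $\kg_i$. By Lemma \ref{std} a), for each $\eps>0$ and outside a negligible event,
\begin{equation}\label{shape}
\bigl|\Delta_z(\bW(\xi_{g^{-1}}))-F_z(g^{-1}B(0))+F_z(B(0))\bigr|\le\eps ,
\end{equation}
and likewise for $\bW'$ and $g'$.

Let $\sigma,\sigma'$ be the laws of $\xi_{g^{-1}},\xi_{g'^{-1}}$. Let $\omega=(\xi_j,\xi'_j)_{j\ge1}$ have law $(\sigma\otimes\sigma')^{\otimes\mathbb N}$ and be independent of $z$. A \emph{web} is a fixed finite expression formed from the $\bW(\xi_j)$ and $\bW'(\xi'_j)$ with sums and intersections. A \emph{copy} of such an expression is obtained by replacing its variables with new ones. Webs are $G$-equivariant functions of $\omega$, and we need two further properties of them.

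First, the orthogonal projectors onto the levels of $\bW(\xi)$ are regular functions of $\xi$. By linear algebra over the field of rational functions, the levels of a web have constant dimension and rational orthogonal projectors outside the zero set of a non-zero regular function. We call such $\omega$ \emph{generic}, and identify expressions that agree generically. Let $U,U'$ be two such subspaces. The sum of the orthogonal projectors onto $U^\perp$ and $U'^\perp$ has kernel $U\cap U'$, and the product of its non-zero eigenvalues is a non-zero rational function. By Lemma \ref{std} b), for each $\eps>0$ and outside a negligible event, $\omega$ is generic and
\begin{equation}\label{angle}
\dist(w,U\cap U')\le e^{\eps n}\bigl(\dist(w,U)+\dist(w,U')\bigr)\qquad\text{for all }w\in\kg .
\end{equation}

Second, by equivariance, the generic values of such a subspace $U$ span an ideal. A subspace that does not contain this ideal does not contain a generic value of $U$. Hence \emph{the sum of $d$ copies of $U$ is this ideal}.

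\begin{lemma}\label{lemweb}
Let $\bU,\bU'$ be webs and $\eta>0$. Outside a negligible event, we have
\begin{enumerate}
\item $\Delta_z(\bU\cap\bU')+\Delta_z(\bU+\bU')\le\Delta_z(\bU)+\Delta_z(\bU')+\eta$;
\item $\Delta_z(\bU)>-\eta$ whenever $z\in Z_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a_1<\dots<a_q$ include the jumps of $\bU$ and $\bU'$, and let $a_0<a_1$. Up to a bounded dilation, $B[\bU]$ is defined by the conditions $\dist(w,U_{a_{l-1}})\le e^{-a_ln}$, $1\le l\le q$. So \eqref{angle} gives $B[\bU]\cap B[\bU']\subseteq e^{2\eps n}B[\bU\cap\bU']$. Also $B[\bU]+B[\bU']\subseteq2B[\bU+\bU']$. Item a) now follows from Lemma \ref{lemconvex} and Markov's inequality.

Let $\eta_*<\infty$ be the infimum of the $\eta>0$ for which b) holds for all webs, and suppose $\eta_*>0$. Put $\eta=(1-\frac1{2d})\eta_*$. For some web $\bU$, the event $\{z\in Z_0,\,\Delta_z(\bU)\le-\eta\}$ is large along a subsequence. By Jensen's inequality, so is the event that this happens simultaneously for $d$ copies $\bU_1,\dots,\bU_d$. Put $\bS_j=\bU_1+\dots+\bU_j$. By a), outside a negligible event,
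\[
\Delta_z(\bS_d)+\sum_{j=2}^d\Delta_z(\bS_{j-1}\cap\bU_j)\le\sum_{j=1}^d\Delta_z(\bU_j)+\eps .
\]
The levels of $\bS_d$ are ideals, and the $\bS_{j-1}\cap\bU_j$ are webs. We obtain $-(d-1)\eta_*\le-d\eta+O(\eps)$ for every $\eps>0$. This contradicts $d\eta=(d-\frac12)\eta_*$.
\end{proof}

Claim (A) follows from \eqref{shape} and Lemma \ref{lemweb} b).

\subsection{A finite set with small projections}

From now on we assume the hypothesis of (B). By \eqref{shape} and Fubini's theorem, there is a large set $Z\subseteq Z_0$ and, for each $z\in Z$, a set $S_z\subseteq\cF^2$ with $\sigma\otimes\sigma'(S_z)\gtrapprox1$ on which $\Delta_z(\bW(\xi))\le o(1)$ and $\Delta_z(\bW'(\xi'))\le o(1)$. These bounds are uniform in $z$.

Condition $z$ to lie in $Z$ and then, given $z$, condition each $(\xi_j,\xi'_j)$ to lie in $S_z$. On any fixed number of variables, the new law has density $\lessapprox1$ with respect to the old one, so negligible events have new probability $o(1)$. Lemma \ref{lemweb} and an induction on the length of the expression show that
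\begin{equation}\label{tight}
\Delta_z(\bU)\to0\text{ in probability under the new law, for every web }\bU .
\end{equation}

Let $W_i\subseteq\kg_i$ be the $\lambda_i$-eigenspace, which is the highest restricted root space. Put $W(kP)=k\bigoplus_iW_i$. Let $\cL$ be the set of expressions formed from $0$, $\kg$ and the $W(\xi_j)$ with sums and intersections. For a graded subspace $U$, let $[U]$ be the filtration whose $i$-th component is $0$ for $a<-\lambda_i$, is $U^{(i)}$ for $-\lambda_i\le a<-\zeta\lambda_i$, and is $\kg_i$ afterwards. We write $B[U]$ for its body. The map $U\mapsto[U]$ respects sums and intersections. The sum of $d$ copies of $\bW$ is $[\kg]$, the sum of $d$ copies of $\bW'$ is $[0]$, and $[W]=\bW+[0]$. So \eqref{tight} applies to $[U]$ for all $U\in\cL$. Note that
\[
\ell([0])-\ell([U])=h(U):=(1-\zeta)\sum_i\alpha_i\lambda_i\dim U^{(i)} .
\]

Choose a maximal chain of ideals belonging to $\cL$, and two consecutive terms $\kn$ and $\kn\oplus\kv$, where $\kv=\bigoplus_{i\in I}\kg_i$. It suffices to show that $\alpha_i\in\{0,1\}$ for $i\in I$. Put $\cL_\kv=\{U\cap\kv:U\in\cL\}$. Since all subspaces are graded, $\cL_\kv$ is stable under sums and intersections, and $\kn\oplus U\in\cL$ for $U\in\cL_\kv$. By maximality, the only ideals in $\cL_\kv$ are $0$ and $\kv$.

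Put $R_i=e^{(1-\zeta)\lambda_in}$ and $Q_\rho=\sum_{i\in I}B^{\kg_i}_{\rho_i}$. We write $\cN$ for the covering number at scale $1$.

\begin{lemma}\label{lemset}
There is a $1$-separated set $A\subseteq\kv$, contained in a translate of $Q_R$, with the following properties.
\begin{enumerate}
\item $|A|\approx e^{h(\kv)n}=\prod_{i\in I}R_i^{\alpha_id_i}$.
\item If $1\le\rho_i\le R_i$ for all $i$, every translate of $Q_\rho$ contains $\lessapprox\prod_{i\in I}\rho_i^{\alpha_id_i}$ points of $A$.
\item Let $A'\subseteq A$ with $|A'|\approx|A|$, and fix finitely many $U\in\cL_\kv$. For every $\omega$ in a large set, there is $A''\subseteq A'$ with $|A''|\approx|A|$ such that, for each of these $U$,
\[
\cN(A''\bmod U(\omega))\lessapprox e^{-h(U)n}|A| .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $C_0=B[\kn]$ and $C_1=B[\kn\oplus\kv]$. As $\cL$ is countable, \eqref{tight} and \eqref{doubling} allow us to shrink $Z$ so that the following hold uniformly for $z\in Z$. For fixed $t>0$, we have $\theta(z+tC_0)\approx\theta(z+C_0)$ and $\theta(z+tC_1)\approx\theta(z+C_1)$. For each finite family of $U\in\cL_\kv$, there is a large set of $\omega$ on which $\Delta_z([\kn\oplus U])=o(1)$ for all members of the family. The latter applies in particular to $U=0$ and $U=\kv$.

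The integral of $\theta(z+C_1)/\theta(Z\cap(z+C_1))$ over $Z$ is $O(1)$, by the proof of \eqref{doubling}. So some $z_0\in Z$ satisfies $\theta(Z\cap(z_0+C_1))\approx\theta(z_0+C_1)=:M$. Let $A_0$ be a maximal subset of $Z\cap(z_0+C_1)$ whose non-zero differences lie outside $C_0$. For $z\in A_0$ we have $\theta(z+C_1)\approx M$, hence $\theta(z+C_0)\approx e^{-h(\kv)n}M$. The sets $z+\frac12C_0$ are disjoint and the sets $z+C_0$ cover $Z\cap(z_0+C_1)$. Therefore $|A_0|\approx e^{h(\kv)n}$.

Let $\Phi:\kg\to\kv$ be the projection, followed by the dilation of $\kg_i$ by $e^{-\zeta\lambda_in}$. Up to a bounded dilation, $B[\kn\oplus U]$ is the set of $w\in C_1$ with $\dist(\Phi w,U)\le1$. In particular, a unit ball contains the images of $O(1)$ points of $A_0$. Let $A$ be a maximal $1$-separated subset of $\Phi(A_0)$. Then a) holds.

For b), let $B(s)$ be the box with $\Phi(B(s))=Q_\rho$ that has the same radii as $C_0$ outside $\kv$. For $z\in A_0$ and fixed $t$, the slope condition and $\Delta_z([\kn])=o(1)$ give $\theta(z+tB(s))\lessapprox\theta(z+C_0)\prod\rho_i^{\alpha_id_i}$. Counting the disjoint sets $z'+\frac12C_0$ it contains proves b).

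For c), Fubini's theorem provides a large set of $\omega$, and for each of them a set $A''$ of the right size whose preimages $z\in A_0$ satisfy
\[
\theta(z+B[\kn\oplus U])\gtrapprox e^{(h(U)-h(\kv))n}M .
\]
Points of $A''$ that are separated modulo $U$ by a large constant give disjoint sets $z+B[\kn\oplus U]$, all contained in $z_0+2C_1$. This bounds their number as required.
\end{proof}

\subsection{Additive structure}

Let $E\in\cL_\kv$ be non-zero of least dimension. Its copies add up to a non-zero ideal in $\cL_\kv$, which must be $\kv$. So if $U\in\cL_\kv$ differs from $\kv$, a new copy of $E$ is not contained in $U$, and meets $U$ trivially by minimality. It follows that every $U\in\cL_\kv$ has a complement in $\cL_\kv$, and that $\kv$ is the direct sum of any $m$ copies of $E$, where $m=\dim\kv/\dim E$. We have $m\ge2$, since $W\cap\kv$ is neither $0$ nor $\kv$. We also have $h(E)=h(\kv)/m$.

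\begin{lemma}\label{lemdoubling}
There is $A'\subseteq A$ with $|A'|\approx|A|$ and $\cN(A'+A')\lessapprox|A|$.
\end{lemma}

\begin{proof}
Take copies $E_0,\dots,E_m$ of $E$. In the decomposition $\kv=E_1\oplus\dots\oplus E_m$, the space $E_0$ projects isomorphically onto each summand. This identifies $\kv$ with $E_0^m$, and $E_0$ with the diagonal. Denote the coordinates by $y_1,\dots,y_m$. The kernels of $y_k$ and of $y_k-y_l$ are sums of $m-1$ of the $E_j$. Apply Lemma \ref{lemset} c) to these kernels. By \eqref{angle}, we may choose $\omega$ so that the identification and its inverse have norm $\lessapprox1$. Round each coordinate to a copy of the standard lattice in $E_0$, and put $M=|A|^{1/m}$. We obtain a set $H$ of $\approx M^m$ points on which each $y_k$ and each $y_k-y_l$ takes $\lessapprox M$ values. Each point of $H$ comes from $\lessapprox1$ points of $A$.

Discard the values of $y_1$ whose fiber in $H$ has less than half the average size. On what remains, $(y_1,y_2)$ takes $\gtrapprox M^2$ values, while $y_1$, $y_2$ and $y_1-y_2$ take $\lessapprox M$ values. By the Balog--Szemer\'edi--Gowers theorem and Ruzsa's triangle inequality \cite[Chapter 2]{TV}, there is a set $Y_1$ of remaining values of $y_1$ with $|Y_1|\approx|Y_1+Y_1|\approx M$. The set $H\cap\{y_1\in Y_1\}$ still has $\approx M^m$ points. Repeating this for each coordinate, we find $\approx M^m$ points of $H$ in a product $Y_1\times\dots\times Y_m$ whose sumset has $\approx M^m$ elements. Let $A'$ be their preimage.
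\end{proof}

Put $D=A'-A'+B^\kv_1$. The Pl\"unnecke--Ruzsa inequality gives $\cN(D+\dots+D)\lessapprox|A|$ for any fixed number of summands. Recall Ruzsa's covering lemma: a set $Y$ is covered by $\vol(Y+Y')/\vol(Y')$ translates of $Y'-Y'$. Thus $D+D$ is covered by $\lessapprox1$ translates of $D$. For $a\in\End(\kv)$, let $\mathsf K(a)$ be the least number of translates of $D$ that cover $aD$. Then
\begin{equation}\label{ring}
\mathsf K(ab)\le\mathsf K(a)\mathsf K(b),\qquad\mathsf K(a\pm b)\lessapprox\mathsf K(a)\mathsf K(b),\qquad\mathsf K(a)=1\text{ if }\|a\|\le e^{-Ln}.
\end{equation}

Let $U_1=W(\xi_1)\cap\kv$, and let $U_2\in\cL_\kv$ be a complement. Denote by $\pi(\omega)\in\End(\kv)$ the projector onto $U_1$ along $U_2$. It is an equivariant rational function of $\omega$, and it preserves each $\kg_i$.

\begin{lemma}\label{lemproj}
For all $\omega$ in a large set $\Omega$, we have $\|\pi(\omega)\|\lessapprox1$ and $\mathsf K(\pi(\omega))\lessapprox1$.
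\end{lemma}

\begin{proof}
Apply Lemma \ref{lemset} c) to $A'$, $U_1$ and $U_2$. By \eqref{angle} we may require $\|\pi\|\lessapprox1$. For $l=1,2$, the pigeonhole principle gives a set $A_l\subseteq A'$ within distance $1$ of a coset of $U_l$, with $|A_l|\gtrapprox e^{h(U_l)n}$. By transversality, $\cN(A_1+A_2)\gtrapprox|A_1||A_2|\gtrapprox|A|$. Ruzsa's covering lemma shows that $D$ is covered by $\lessapprox1$ translates of $(A_1-A_1)+(A_2-A_2)+B^\kv_1$. The image of this set under $\pi$ lies within distance $e^{o(n)}$ of $A_1-A_1\subseteq A'-A'$.
\end{proof}

\subsection{The algebra of projectors and end of the proof}

Let $\cA\subseteq\End(\kv)$ be the unital real algebra generated by the generic values of $\pi$. It does not depend on $n$. The next lemma is what rules out graphs between different factors.

\begin{lemma}\label{lemalg}
We have $\cA=\prod_{i\in I}\cA_i$, where $\cA_i\subseteq\End(\kg_i)$ is simple and acts irreducibly on $\kg_i$.
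\end{lemma}

\begin{proof}
The group $G$ normalizes $\cA$, hence also its radical. The radical is nilpotent, so it maps $\kg_i$ onto a proper $G$-invariant subspace, which is zero. Thus $\cA$ is semisimple and equals its bicommutant.

The commutant $\cA'$ is a $G$-module, and its elements preserve $W(\xi)\cap\kv$ for all $\xi$. Suppose $G$ acts non-trivially on $\cA'$. As $G$ has no compact factor, $\cA'$ contains a lowest weight vector $b$ whose restricted weight $\chi$ is non-zero and antidominant. It commutes with the negative root spaces, under which $\bigoplus_{i\in I}W_i$ generates $\kv$. So $bW_i\ne0$ for some $i$. Since $bW_i\subseteq\bigoplus_jW_j$, we get $\chi=\chi_j-\chi_i$ for some $j$, where $\chi_j$ is the highest root of $\kg_j$. This weight is zero if $j=i$, and is not antidominant if $j\ne i$, a contradiction.

Hence $\cA'$ commutes with $G$, and $\cA$ contains $\Ad(G)_{|\kv}$. The $\kg_i$ are pairwise non-isomorphic irreducible $G$-modules, and $\cA$ preserves them. The lemma follows.
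\end{proof}

We use the following form of the sum-product theorem, in which $\cN_\delta$ is the covering number at scale $\delta$.

\begin{proposition}[He--de Saxc\'e, {\cite[Proposition 2.3]{HS}}]\label{propHS}
Let $\cA$ be a finite-dimensional real semisimple algebra and $\kappa,\eps_0>0$. There are $\eps>0$ and $s\ge1$ such that the following holds for all small $\delta>0$. Let $\Pi\subseteq B^\cA_{\delta^{-\eps}}$ be non-empty. Assume that for every $\rho\ge\delta$, the $\rho$-neighborhood $H^{(\rho)}$ of every proper affine subspace satisfies $\cN_\delta(\Pi\cap H^{(\rho)})\le\delta^{-\eps}\rho^\kappa\cN_\delta(\Pi)$. Then every element of $B^\cA_{\delta^{\eps_0}}$ is within $\delta$ of a sum of at most $s$ products of at most $s$ elements of $\pm\Pi$.
\end{proposition}

\begin{proof}[Proof of Claim (B)]
The restriction of $\pi$ to each $\kg_i$ is non-constant, because its image is. By Lemma \ref{lemalg}, the differences of values of $\pi$ generate $\cA$ as a two-sided ideal. So there is a sum $a$ of products of copies of $\pi$, all in disjoint variables, whose values affinely span $\cA$. Clearing denominators and using Lemma \ref{std} b), we find $\kappa>0$ such that $\PP(a\in H^{(\rho)})\ll\rho^\kappa$ for all proper affine subspaces $H$ and all $\rho\ge\delta:=e^{-Ln}$.

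Condition the variables of each copy of $\pi$ to lie in $\Omega$. Then $\|a\|\lessapprox1$, $\mathsf K(a)\lessapprox1$, and the previous probability is $\lessapprox\rho^\kappa$. Sort the $\delta$-cubes of $\cA$ according to the dyadic size of their mass. One class has total mass $\gg1/n$. Picking one value of $a$ in each cube of that class gives a set $\Pi$ that eventually satisfies the hypotheses of Proposition \ref{propHS}, for any fixed $\eps$. With \eqref{ring}, we conclude that for each fixed $\eps>0$,
\[
\cN(A'+aA')\lessapprox|A|\qquad\text{for all }a\in\cA\text{ with }\|a\|\le e^{-\eps n}.
\]

By the Cauchy--Schwarz inequality, for each such $a$ there are $\gtrapprox|A|^3$ quadruples in $A'$ with $\|z_1-z_2-a(z_3-z_4)\|\le2$. We average this count over $a$, chosen uniformly in $B^\cA_{e^{-\eps n}}$. Given $w=z_3-z_4$, choose dyadic numbers $\rho_i\in[1,R_i]$ comparable to $\max(1,\|w^{(i)}\|)$. By Lemma \ref{lemalg}, the probability that $aw$ falls in a given ball of radius $2$ is $\ll e^{d\eps n}\prod\rho_i^{-d_i}$. Moreover a quadruple contributes only if $z_1-z_2$ and $z_3-z_4$ both lie in a bounded dilate of $Q_\rho$. There are $n^{O(1)}$ choices of $\rho$, so Lemma \ref{lemset} b) gives
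\[
|A|^3\lessapprox e^{d\eps n}\,|A|^2\max_\rho\prod_{i\in I}\rho_i^{(2\alpha_i-1)d_i}.
\]
Using Lemma \ref{lemset} a) and letting $\eps\to0$, we obtain
\[
\sum_{i\in I}\lambda_id_i\,\alpha_i\le\sum_{i\in I}\lambda_id_i\max(0,2\alpha_i-1).
\]
But $\alpha_i\ge\max(0,2\alpha_i-1)$, with equality only for $\alpha_i\in\{0,1\}$. This proves (B), and Theorem \ref{thmlocal}.
\end{proof}

\section{Random translates reach full dimension}\label{secprofile}

In this section we prove Proposition \ref{propfull}, and keep its notation. Let $x,y\sim\nu$ and $g_1,g_2,\ldots\sim\mu$ be independent. Denote by $x_l,y_l,\nu_l$ the images of $x,y,\nu$ under $g_l\cdots g_1$. By Lemma \ref{std} d), e) and the choice of $c_0$, for $l\ge n/2$ and $\rho\in(0,1)$ we have
\begin{equation}\label{spread}
\PP\bigl(\hgt(x_l)\ge\rho^{-1}\bigr)\ll\rho^c,\qquad\PP\bigl(\dist(p_jx_l,p_jy_l)\le\rho\bigr)\ll\rho^c+\cQ(\nu,e^{-c_0n}).
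\end{equation}

\subsection{Spreading in every simple factor}

The second bound in \eqref{spread} only gives spreading in each irreducible quotient. The lattice transfers it to each simple factor. Fix $i$, a small constant $r_0$ and a large constant $C_1$, and put
\[
O_k=\exp\{w\in\kg\,:\,\|w\|\le r_0,\ \|w^{(i)}\|\le e^{-C_1k}\}.
\]

\begin{lemma}\label{lemtrans}
There is $c_1>0$ such that, if $l\ge n/2$ and $k/T$ tends to a positive number, the event $\nu_l(O_kx_l)\,\nu_{l+k}(O_kx_{l+k})\ge e^{-c_1k}$ is negligible.
\end{lemma}

\begin{proof}
Write $O=O_k$ and $g=g_{l+k}\cdots g_{l+1}$. We first show that
\begin{equation}\label{twice}
\PP\bigl(y_l\in O^2x_l\text{ and }y_{l+k}\in O^2x_{l+k}\bigr)\ll e^{-ck}.
\end{equation}
Let $G_j$ be the factor whose Lie algebra contains $\kg_i$. Every $\gamma\in\Lambda_j\smallsetminus\{1\}$ satisfies $\|\Ad(\gamma)_{|\kg_i}-1\|\gg\|\gamma\|^{-C}$. If $G_j$ is simple, this is discreteness. Otherwise $\Lambda_j$ is arithmetic \cite{Mar}, and this is Liouville's inequality (see the beginning of Section \ref{secclose}).

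By \eqref{spread} and Lemma \ref{std} a), we may assume that $x_l=a\Lambda$ with $\|a\|\le e^k$, that $\|g\|\le e^{Lk}$, and that $\dist(p_jx_l,p_jy_l)\ge e^{-c'k}$, where $c'$ is the exponent of Lemma \ref{std} c) for $V=\kg$. Write $y_l=hx_l$ with $h\in O^2$ independent of $g$, and suppose $gy_l=h'gx_l$ with $h'\in O^2$. The element $\gamma=a^{-1}h^{-1}g^{-1}h'ga$ lies in $\Lambda$ and satisfies
\[
\|\gamma\|\ll e^{(2L+2)k},\qquad\|\Ad(\gamma)_{|\kg_i}-1\|\ll e^{(2L+2-C_1)k}.
\]
If $C_1$ is large, its image in $G_j$ is therefore trivial. Let $w,w'$ be the components of $\log h,\log h'$ in the Lie algebra of $G_j$. The operators $\ad(gw)$ and $\ad(w')$ have small eigenvalues and the same exponential, so $gw=w'$. Thus $\|gw\|\le1\le e^{c'k}\|w\|$, which has probability $\ll e^{-c'k}$. This proves \eqref{twice}.

Next, for every probability measure $\nu'$ on $X$ and every $g\in G$,
\[
\int\frac{\nu'(Ox)\,\nu'(g^{-1}Ogx)}{\nu'(O^2x\cap g^{-1}O^2gx)}\dd\nu'(x)\le1 .
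\]
Indeed, expand the numerator as an integral over two points $y,y'$. Then $x$ ranges over $Oy\cap g^{-1}Ogy'$, and this set is contained in the one appearing in the denominator. For $\nu'=\nu_l$ and $x=x_l$, the expectation of the denominator is the left side of \eqref{twice}. Two applications of Markov's inequality finish the proof.
\end{proof}

\subsection{The limit profile}

Suppose that Proposition \ref{propfull} fails for some $\eta_0>0$. Along a subsequence, its exceptional event is large. After multiplying $T$ by $1-o(1)$, we may assume that $T$ is an integer, eventually divisible by any given integer. For rational $t\le0$ and $s\in(0,\infty)^r$, put
\[
u_T(t,s)=-\frac1T\log\nu_{m+tT}\bigl(\exp(B_T(s))\,x_{m+tT}\bigr).
\]
Note that $m+tT\ge n/2$ eventually. We write $\one=(1,\dots,1)$.

\begin{lemma}\label{lemprofile}
There is a Lipschitz function $u\ge0$ on $(-\infty,0]\times(0,\infty)^r$ with the following properties. In c) and d), the parameters $t,s,\tau$ are rational, $\tau>0$ and $t+\tau\le0$.
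\begin{enumerate}
\item $u(0,\one)\le d-\eta_0$.
\item The slopes of $u$ in the variable $s_i$ lie in $[0,d_i]$.
\item If $\max_is_i\ge C_1\tau$, then $u(t,s)+u(t+\tau,s)\ge c_1\tau$.
\item Let $\eta>0$ be rational and let $\eps$ be given by Theorem \ref{thmlocal}. Assume $4L\tau<\min_is_i$, and that for some $\alpha\in[0,1]^r$,
\[
u(t,s+\tau s')\ge u(t,s)+\tau\sum_i\alpha_id_is'_i-\tau\eps/2\qquad\text{for all }s'\in[-L,L]^r.
\]
Then $u(t+\tau,s)\ge u(t,s)-\eta\tau$. If moreover some $\alpha_i$ lies in $[\eta,1-\eta]$, then $\max\{u(t+\tau,s),u(t+\zeta\tau,s)\}\ge u(t,s)+\eps\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
We choose, for each index, one outcome in the exceptional event, so as to eventually avoid each of the countably many negligible events that appear below for rational values of the parameters.

The set $\{\hgt\le e^{T\min s_i/2}\}$ contains $x_{m+tT}$ outside a negligible event, and is covered by $O(e^{dT\max s_i})$ balls of radius $\frac14e^{-T\max s_i}$. Hence $0\le u_T(t,s)\le d\max s_i+1$ outside a negligible event. After extraction, $u_T$ converges at all rational points to a function $u$.

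We now linearize. Fix rational $t,s$ and put $l=m+tT$. Cover the set above by sets $\exp(B_T(\frac23s))y_a$, in such a way that the sets $\exp(2B_T(\frac23s))y_a$ are embedded and have bounded overlap. Let $\theta_a$ be the pull-back of $\nu_l$ to $2B_T(\frac23s)$, and write $x_l=\exp(z)y_a$ with $z\in B_T(\frac23s)$. Let $Q$ be a symmetric convex body with $B_T(\frac54s)\subseteq Q\subseteq B_T(\frac34s)$. Distinct ideals commute and $\frac23+\frac34>\frac54$. So the Baker--Campbell--Hausdorff formula gives, for large $T$,
\begin{equation}\label{chart}
\theta_a(z+\tfrac12Q)\le\nu_l(\exp(Q)x_l)\le\theta_a(z+2Q).
\end{equation}
By bounded overlap, an event that is negligible for each normalized $\theta_a$, uniformly in $a$, is negligible for $x_l$. By \eqref{doubling}, we may then ignore the factors $\frac12$ and $2$. The same inequality yields b) for nearby rational points, hence for all of them.

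For $k=\tau T$ and $g=g_{l+k}\cdots g_{l+1}$, we have
\[
\nu_{l+k}\bigl(\exp(B_T(s))x_{l+k}\bigr)=\nu_l\bigl(\exp(g^{-1}B_T(s))x_l\bigr).
\]
Outside a negligible event, $g^{-1}B_T(s)$ lies between $B_T(s+L\tau\one)$ and $B_T(s-L\tau\one)$. With b), this shows that $u$ is Lipschitz in $t$ as well, so it extends to the whole domain. Since $u_T(t,\cdot)$ is monotone, it converges locally uniformly. Item a) now expresses that the chosen outcomes are exceptional, and c) follows from Lemma \ref{lemtrans}.

For d), dilate each $\kg_i$ so that $B_T(s)$ becomes $B_k(0)$. This commutes with $G$ and turns $B_T(s+\tau s')$ into $B_k(s')$. Apply Theorem \ref{thmlocal}, with $k$ in place of $n$, to the dilated and normalized $\theta_a$, to $g$, and to $g'=g_{l+\zeta k}\cdots g_{l+1}$. These elements are independent of $(\nu_l,x_l)$. All the bodies involved satisfy \eqref{chart}, because $4L\tau<\min s_i$. Passing to the limit gives d).
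\end{proof}

\subsection{Proof of full dimension}

\begin{proof}[Proof of Proposition \ref{propfull}]
We show that no function has the properties listed in Lemma \ref{lemprofile}.

Consider a point where $u$ is differentiable, and put $\alpha_i=\partial_{s_i}u/d_i$. Given $\eta$, the hypothesis of d) holds for small $\tau$ at all sufficiently close rational points. Thus $\partial_tu\ge-\eta$ for every $\eta$. By Rademacher's theorem, $u$ is non-decreasing in $t$. Let
\[
v(s)=\lim_{t\to-\infty}u(t,s).
\]
The convergence is locally uniform, $v$ is Lipschitz, and $v(s)\gg\max_is_i$ by c).

Call $p$ a subgradient of $v$ at $s$ if $v(s')\ge v(s)+\langle p,s'-s\rangle-o(\|s'-s\|)$. We claim that then $p_i\in\{0,d_i\}$ for all $i$. By b), we can write $p_i=\alpha_id_i$ with $\alpha\in[0,1]^r$. Suppose that some $\alpha_i$ lies in $[\eta,1-\eta]$. For small $\tau$ and a rational point $\bar s$ very close to $s$, the hypothesis of d) holds at $(t,\bar s)$ for all sufficiently negative $t$. Letting $t\to-\infty$ gives $v(\bar s)\ge v(\bar s)+\eps\tau$, which is absurd.

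For $\delta>0$ and $s\in(2d\delta,\infty)^r$, consider the inf-convolution
\[
v_\delta(s)=\inf_{s'}\Bigl(v(s')+\frac{\|s-s'\|^2}{2\delta}\Bigr).
\]
As $v$ is $d$-Lipschitz, $v_\delta=v+O(\delta)$ and the infimum is attained at an interior point $s'$. The vector $p=(s-s')/\delta$ is a subgradient of $v$ at $s'$. If $e_i$ is the $i$-th basis vector, then $v_\delta(s+he_i)\le v_\delta(s)+p_ih+h^2/(2\delta)$. So the restriction $\varphi(h)$ of $v_\delta$ to a half-line of direction $e_i$ has derivative $0$ or $d_i$ wherever it is differentiable. Moreover $\varphi(h)-h^2/(2\delta)$ is an infimum of affine functions, hence concave. Therefore $\varphi'$ cannot jump from $0$ to $d_i$, and it is non-increasing. Since $\varphi$ is unbounded, $\varphi'=d_i$ everywhere.

Letting $\delta\to0$, we see that $v(s)-\sum_id_is_i$ is constant. The constant is non-negative because $v\ge0$. Thus $u(0,\one)\ge v(\one)\ge d$, contradicting a).
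\end{proof}

\section{Concentration comes from finite orbits}\label{secclose}

In this section we prove Proposition \ref{propclose}, and keep its notation.

As $G$ is adjoint and $\Lambda$ is irreducible and arithmetic, there are a number field $k$, an absolutely simple adjoint $k$-group $\bG$ and a set $S$ of infinite places with the following properties \cite[Chapter IX]{Mar}. We have $G=\prod_{v\in S}\bG(k_v)^\circ$, and $\bG(k_v)$ is compact at the other infinite places. If $V$ is the Lie algebra of $\bG$ over $k$, then $\Lambda$ has finite index in the stabilizer, within $G\cap\bG(k)$, of an $\cO_k$-lattice $L_0\subseteq V$. We view $G$ inside the algebra $\cE=\End_k(V)\otimes_kk_S$, where $k_S=\prod_{v\in S}k_v$. Traces take values in $k_S$.

We write $a\doteq b$ if the distance from $a$ to $b$ is eventually at most $e^{-cn}$ for some $c>0$. This relation is unaffected by factors of size $N^{O(1)}$. A number in $k$, or a matrix over $k$ in a fixed basis of $V$, is \emph{tame} if its Weil height is $N^{O(1)}$. Tame numbers are stable under the field operations, and elements of $\Lambda$ of norm $N^{O(1)}$ are tame. By Liouville's inequality, a non-zero element of $k$ of height $H$ has absolute value between $H^{-O(1)}$ and $H^{O(1)}$ at each infinite place. In particular, tame matrices with $a\doteq b$ are eventually equal.

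For a sequence of probability measures $\theta$ on $X$, let $\Gamma_\theta$ be the set of $\gamma\in G$ for which $\theta$ admits self-couplings $(z,z')$ such that $\gamma z\doteq z'$ with probability $1-o(1)$. Couplings can be composed, so $\Gamma_\theta$ is a subgroup of $G$. Its elements do not depend on the index.

\subsection{An almost invariant measure}

\begin{lemma}\label{lembridge}
Along a subsequence, there is a probability measure $\theta$ with the following properties.
\begin{enumerate}
\item It is supported on at most $N^2$ points. They have height $N^{O(1)}$ and are of the form $gx$, with $g\in\Gamma_\mu$ and $\|g\|\le e^{o(n)}$.
\item For every $l\ge1$, the group $\Gamma_\theta$ has full measure for $\check\mu^l*\mu^l$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\PP=\mu^{\otimes m}$, $x_q=g_q\cdots g_1x$ and $y_q=(g_m\cdots g_{q+1})^{-1}y$. Let $\PP'$ be $\PP$ conditioned on $x_m\in B_{e^{-n}}(y)$, so that $\PP'\le N\PP$. The moment assumption gives $\prod\|g_q\|\le e^{O(m)}$ outside a set of $\PP$-measure $e^{-m}=o(1/N)$. So with $\PP'$-probability $1-o(1)$, we have $\dist(x_q,y_q)\le\rho:=e^{-n/2}$ for all $q$.

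Choose $b\to\infty$ with $b\log N=o(m)$, and cut $(m/2,m]$ into blocks of length $b$. The relative entropy of $\PP'$ with respect to $\PP$ is at most $\log N$. Expand it by the chain rule, once forward and once backward. For some block $(q,q+b]$, both conditional terms are $o(1)$. Let $\theta,\theta'$ be the laws of $x_q,y_{q+b}$ under $\PP'$. The point $x_q$ depends only on the letters before the block, and $y_{q+b}$ only on those after it. By Pinsker's inequality, the joint law of the block and $x_q$ is within $o(1)$ of $\mu^{\otimes b}\otimes\theta$ in total variation. The same holds for $y_{q+b}$ and $\theta'$.

Consequently, for all $w$ outside a set of $\mu^b$-measure $o(1)$, the measures $w\theta$ and $\theta'$ can be coupled at distance at most $\rho$ with probability $1-o(1)$. Given $l$, apply this to $w$ and to the word $\tilde w$ obtained by resampling its first $l$ letters. The element $\gamma=\tilde w^{-1}w$ has law $\check\mu^l*\mu^l$. Thus the least probability of $\dist(\gamma z,z')>e^{-n/3}$, over self-couplings of $\theta$, tends to $0$ in measure as a function of $\gamma$. Along a subsequence it tends to $0$ almost everywhere, for every $l$. This proves b).

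Let $Y$ be the set of points $z$ with $\PP(\dist(y_q,z)\le\rho)\ge N^{-2}$. A subset of $Y$ with mutual distances greater than $2\rho$ has at most $N^2$ elements. Since $x_q$ and $y_q$ are independent under $\PP$, we have $\PP(x_q\notin Y,\,\dist(x_q,y_q)\le\rho)\le N^{-2}$. By Lemma \ref{std} d), we also have $\PP(\hgt(x_q)>N^C)\le N^{-2}$ for some $C$. Both events have $\PP'$-probability $o(1)$. So we obtain a) by removing a mass $o(1)$ from $\theta$, moving the rest by at most $2\rho$, and normalizing. This does not change $\Gamma_\theta$.
\end{proof}

Let $\Gamma_0$ be the group generated by the sets $(\supp\mu)^{-l}(\supp\mu)^l$, $l\ge1$. Then
\begin{equation}\label{normalize}
g^{-1}\Gamma_0g\subseteq\Gamma_0\qquad\text{for all }g\in\supp\mu .
\end{equation}
So the Zariski closure of $\Gamma_0$ is normal in $G$. The quotient has a Zariski-dense cyclic subgroup, hence is trivial. The closure of $\Gamma_\theta$ contains $\Gamma_0$ by b). Therefore both $\Gamma_0$ and $\Gamma_\theta$ are Zariski-dense.

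\subsection{Most pairs of points are commensurable}

\begin{lemma}\label{lemcomm}
Let $\theta$ be a probability measure supported on a set $F$ of $N^{O(1)}$ points $z=a_z\Lambda$, with $\|a_z\|\le N^{O(1)}$. Assume that $\Gamma_\theta$ is Zariski-dense. Then, with $\theta\otimes\theta$-probability $1-o(1)$, there is a tame $h\in G\cap\bG(k)$ such that $a_z^{-1}a_{z'}\doteq h$.
\end{lemma}

\begin{proof}
Choose a finite set $\Sigma\subseteq\Gamma_\theta$ generating a Zariski-dense subgroup. Let $\mu_\Sigma$ be the average of the measures $\frac12(\delta_\gamma+\delta_{\gamma^{-1}})$, $\gamma\in\Sigma$. The coupling attached to $\gamma$, restricted to the pairs with $\gamma z\doteq z'$, defines a sub-Markov operator $M_\gamma$ on $L^2(\theta)$. Its adjoint is sub-Markov and corresponds to $\gamma^{-1}$. The operator
\[
\cM=\frac1{2|\Sigma|}\sum_{\gamma\in\Sigma}\bigl(M_\gamma\otimes M_\gamma+M_\gamma^*\otimes M_\gamma^*\bigr)
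\]
is a self-adjoint contraction of $L^2(\theta\otimes\theta)$, and $\langle\cM1,1\rangle\to1$. So the function $1$ is within $o(1)$ of the spectral subspace of an interval $[1-o(1),1]$. If $\Omega\subseteq F^2$ has measure bounded away from $0$, the projection of $1_\Omega$ to that subspace has norm bounded away from $0$. Hence $\langle\cM^{2l}1_\Omega,1_\Omega\rangle\ge e^{-o(l)}$ whenever $l\to\infty$. Some pair in $\Omega$ then reaches some pair in $F^2$ in $2l$ steps with probability at least $e^{-o(l)}|F|^{-2}$.

Fix $v\in S$. Let $c$ be the exponent of Lemma \ref{std} c) for $\mu_\Sigma$ acting by conjugation on the traceless part of $\End(V\otimes k_v)$. This representation has no non-zero fixed vector, by Schur's lemma. Take $l=\lceil C\log N\rceil$ with $C$ large. By the previous paragraph, for all $(z,z')$ outside a set of measure $o(1)$, there are $(z_1,z_1')\in F^2$ and a set $H\subseteq\supp\mu_\Sigma^{2l}$ with $\mu_\Sigma^{2l}(H)\ge e^{-cl}$, such that $wz\doteq z_1$ and $wz'\doteq z'_1$ for all $w\in H$. Here the errors are amplified along the word by at most $N^{O(1)}$.

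Fix such a pair and $w_0\in H$, and put $a=a_z$, $a'=a_{z'}$. For $w\in H$, there are tame elements $\lambda_w,\lambda'_w\in\Lambda$ with
\[
a\lambda_wa^{-1}\doteq w_0^{-1}w\doteq a'\lambda'_wa'^{-1}.
\]
Thus $h_0=a^{-1}a'$ solves, up to $\doteq$, the $k$-linear system $\lambda_wh=h\lambda'_w$, $w\in H$. A non-zero minor of maximal size is tame. By Cramer's rule and Liouville's inequality, the space of solutions has a tame basis, and $h_0\doteq h_0'$ for some exact solution $h'_0\in\cE$. In particular this space is non-zero.

If it had dimension at least $2$, there would be a solution $h$ over $k_v$ such that $b=aha'^{-1}$ is traceless of norm $1$. Then $wbw^{-1}\doteq w_0bw_0^{-1}$ for all $w\in H$. Lemma \ref{std} c) would give $\mu_\Sigma^{2l}(H)\ll e^{-2cl}$, a contradiction.

So $h_0\doteq t_0h_1$, with $h_1\in\End_k(V)$ tame and $t_0\in k_S$. Choose $e,e'\in V$ with $[e,e']\ne0$. As $h_0$ preserves the bracket, $h_1[e,e']\doteq t_0[h_1e,h_1e']$, and the left side has norm at least $N^{-O(1)}$. Taking a ratio of coordinates shows that $t_0\doteq t$ for a tame $t\in k$. Put $h=th_1$. The equations of $\bG$ vanish at $h$ up to $\doteq$, hence exactly. Finally $h$ lies in the identity component $G$, since $h\doteq h_0$.
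\end{proof}

\subsection{Integrality}

Let $\theta$ be given by Lemma \ref{lembridge}. By Lemma \ref{lemcomm} and Fubini's theorem, there is $a\in G$ of norm $N^{O(1)}$ such that, with $\theta$-probability $1-o(1)$, $z\doteq ah_z\Lambda$ for a tame $h_z\in G\cap\bG(k)$.

Let $\gamma\in\Gamma_\theta$. For most pairs $(z,z')$ in its coupling, we have $a^{-1}\gamma a\doteq h_{z'}\lambda h_z^{-1}$ with $\lambda\in\Lambda$ tame. Tame approximations are unique, so the right side is a single element $\phi(\gamma)\in G\cap\bG(k)$. For the same reason, $\phi(\gamma\gamma')=\phi(\gamma)\phi(\gamma')$ eventually. Note that $\tr\phi(\gamma)\to\tr\gamma$ in $k_S$. Moreover $\phi(\gamma)h_zL_0=h_{z'}L_0$. Hence the law $\hat\theta$ of the lattice $h_zL_0$ satisfies
\begin{equation}\label{almostinv}
\|\phi(\gamma)\hat\theta-\hat\theta\|_{\mathrm{TV}}\to0\qquad\text{for every }\gamma\in\Gamma_\theta .
\end{equation}
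Fix a non-principal ultrafilter $\cU$ on the set of indices.

\begin{lemma}\label{lemint}
For every $\gamma\in\Gamma_\theta$, we have $\tr\phi(\gamma)=\tr\gamma\in\cO_k$ for $\cU$-almost all indices.
\end{lemma}

The proof selects a place by the product formula, as in Breuillard's uniform Tits alternative \cite{Bre}. It then applies a form of Furstenberg's lemma to a random seminorm; compare \cite{BDL}.

\begin{proof}
The numbers $\tr\phi(\gamma)$ are bounded at every infinite place, by convergence in $S$ and by compactness outside $S$. It is thus enough to prove that they are $\cU$-almost always integral, since they then take finitely many values.

Let $\Gamma'\subseteq\Gamma_\theta$ be a finitely generated Zariski-dense subgroup containing $\gamma$. The sequence $\phi$ defines a representation of $\Gamma'$ over the ultrapower $\overline\Q{}^{\cU}$. Every subgroup of finite index contains $(\dim V)^2$ elements $b_i$ with $\det(\tr b_ib_j)\ne0$. As traces converge, such a subgroup acts irreducibly in this representation. Choose a finite set $\Sigma\subseteq\Gamma'$, containing $\gamma$, whose traces generate the trace field of the representation. Let $\KK\subseteq\overline\Q{}^{\cU}$ be the algebraic closure of this field. It is countable. Being irreducible with traces in $\KK$, the representation preserves a $\KK$-form $V_0$.

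For a finite place $v$, put $l_v=\max_{\sigma\in\Sigma}\log^+|\tr\phi(\sigma)|_v$. Let $\mathsf h=\sum_vn_vl_v$, where $n_v$ is the local degree divided by the global degree, so that $\mathsf h$ does not change under field extension. Suppose $\mathsf h>0$ for $\cU$-almost all indices, and discard the others. Then $\mathsf h\gg1$, so the traces of $\phi(\Sigma)$ have logarithmic height $O(\mathsf h)$. This property is preserved by field operations and by taking roots of polynomials of bounded degree. Hence it holds for all elements of $\KK$.

Enumerate $\KK^\times=\{t_1,t_2,\dots\}$. By the product formula, we can choose non-zero representatives and constants $C_j$ with $\sum_vn_v\bigl|\log|t_j|_v\bigr|\le C_j\mathsf h$. At the $J$-th index, in a number field containing $t_1,\dots,t_J$, we get
\[
\sum_vn_v\sum_{j\le J}\frac{\bigl|\log|t_j|_v\bigr|}{2^jC_j}\le\sum_vn_vl_v .
\]
So there is a finite place $v$, depending on the index, with $l_v>0$ and $\bigl|\log|t_j|_v\bigr|\le2^jC_jl_v$ for all $j\le J$. Extend it to $\overline\Q$. The formula $|t|=\lim_\cU|t|_v^{1/l_v}$ defines an ultrametric absolute value on $\KK$, for which some $\sigma\in\Sigma$ has $|\tr\phi(\sigma)|>1$. As $\det\phi(\sigma)=1$, this element has eigenvectors $e,e'\in V_0$ whose eigenvalues have different absolute values.

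An $\cO_k$-lattice in $V$ defines a $v$-adic norm on $V\otimes_k\overline\Q$. Raise it to the power $1/l_v$, and scale it so that its maximum on a fixed basis of $V_0$ is $1$. Choosing representatives for the countably many vectors of $V_0$, we turn $\hat\theta$ into a probability measure on the compact metrizable space $[0,\infty]^{V_0}$. Its limit along $\cU$ is the law of a random non-zero seminorm $\mathsf n$ on $V_0$. By \eqref{almostinv}, the law of $\mathsf n$ modulo scaling is $\Gamma'$-invariant.

The kernel of $\mathsf n$ is a random proper subspace with invariant law. There are only countably many subspaces, so each value taken with positive probability has a finite orbit. By irreducibility, the kernel is almost surely zero. Then $\log(\mathsf n(e)/\mathsf n(e'))$ is a real random variable. Applying $\sigma$ shows that its law is invariant under a non-zero translation, which is impossible.
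\end{proof}

\begin{lemma}\label{lemorbit}
The group $\Gamma_\mu$ has a finite orbit in $X$.
\end{lemma}

\begin{proof}
By Zariski density, $\Gamma_\theta$ contains a $k_S$-basis $(b_j)$ of $\cE$. The coordinates of $\gamma\in\Gamma_\theta$ in this basis are determined by the numbers $\tr(\gamma b_j)$ and $\tr(b_ib_j)$. By Lemma \ref{lemint}, they lie in $\delta^{-1}\cO_k$, where $\delta=\det(\tr b_ib_j)$. Let $\iota:\cE\to\cE$ be the $k_S$-linear map sending $b_j$ to $\phi(b_j)$. By the same lemma, each $\gamma\in\Gamma_\theta$ satisfies $\iota(\gamma)=\phi(\gamma)$ for $\cU$-almost all indices.

Apply this to the products $b_ib_j$ and to the generators of a finitely generated Zariski-dense subgroup of $\Gamma_\theta$. For $\cU$-almost all indices, $\iota$ is then an algebra automorphism preserving $G$. The maps $b\mapsto a\iota(b)a^{-1}$ tend to the identity. So we can fix an index for which $\iota$ is an inner automorphism of $G$.

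Conjugating $\mu$ does not affect the statement. We may therefore assume that $\Gamma_\theta$ lies in a finitely generated $\cO_k$-submodule of $\End_k(V)$. Then $\Gamma_\theta$ is a subgroup of $\bG(k)$ preserving a lattice, so it is discrete in $G$. By Lemma \ref{lembridge} b), it contains $\Gamma_0$. Thus $\cO_k[\Gamma_0]$ is a lattice in $\End_k(V)$. For $g\in\supp\mu$, conjugation by $g^{-1}$ maps this lattice into itself by \eqref{normalize}. It has determinant $1$, so it preserves the lattice. The representation of $\bG$ on $\End(V)$ is faithful. Hence $\Gamma_\mu$ is contained in a group commensurable with $\Lambda$.
\end{proof}

\subsection{Proof of the closing statement}

\begin{proof}[Proof of Proposition \ref{propclose}]
Let $\theta_1$ be the uniform measure on a finite $\Gamma_\mu$-orbit, and let $a_1\Lambda$ be a point of this orbit. Both are independent of the index. Lemma \ref{lemcomm} applies to $\frac12(\theta+\theta_1)$. It shows that some point $gx$ in the support of $\theta$ satisfies $gx\doteq a_1h\Lambda$, with $h\in G\cap\bG(k)$ tame.

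There is a positive integer $q\le N^{O(1)}$ with $qL_0\subseteq hL_0\subseteq q^{-1}L_0$. The subgroup of $\Lambda$ acting trivially on $q^{-1}L_0/qL_0$ has index $N^{O(1)}$ and preserves $hL_0$. The group $h\Lambda h^{-1}$ has bounded index in the stabilizer of $hL_0$. Hence $\Lambda\cap h\Lambda h^{-1}$ has index $N^{O(1)}$ in $\Lambda$. Since $\Gamma_\mu\cap a_1\Lambda a_1^{-1}$ has bounded index in $\Gamma_\mu$, the orbit of $a_1h\Lambda$ has at most $N^{O(1)}$ elements. Finally $g\in\Gamma_\mu$ and $\|g\|\le e^{o(n)}$, so $x\doteq g^{-1}a_1h\Lambda$, which is a point of the same orbit.
\end{proof}

\end{document}
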